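\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\eps}{\epsilon}
\newcommand{\T}{\mathsf{T}}

\begin{document}
\title{Faster Clique Counting from Anticommuting Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical algorithm for counting $k$-cliques in an $n$-node graph splits the clique into three equal parts and multiplies two matrices. With the current bound $\omega\le 9/4$ it takes $n^{0.75k+O(1)}$ time. Vassilevska Williams and Zamir recently showed that this approach can be improved by some constant in the exponent per vertex. How large can the improvement be?

We give a deterministic algorithm that counts $k$-cliques in $O(n^{0.7423k+51})$ time. For example, it counts $12$-cliques in $O(n^{8.966})$ time and $198$-cliques in $O(n^{147})$ time, where the classical exponents are $9$ and $148.5$. As consequences,
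\begin{itemize}
\item induced or non-induced copies of any $k$-vertex pattern can be counted within the same general bound, and
\item Max $2$-CSP on $N$ variables over any domain of size $q$ can be solved in $q^{0.7423N+O(1)}$ time.
\end{itemize}
The algorithm performs six matrix products. It uses anticommuting matrices, together with a Ruzsa--Szemer\'edi graph, to make these products smaller than the ones a partition of the clique would give.
\end{abstract}

\section{Introduction}

Detecting a clique on $k$ vertices is a standard source of hardness inside polynomial time. Ne\v{s}et\v{r}il and Poljak~\cite{NP85} reduced it to triangle detection in 1985. Their algorithm takes $n^{\omega k/3+o(1)}$ time when $3$ divides $k$, where $\omega$ is the matrix multiplication exponent. Eisenbrand and Grandoni~\cite{EG04} handled the other values of $k$ with rectangular products. For four decades the exponent for large $k$ moved only when $\omega$ did, which suggested the following hypothesis.

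\begin{hypothesis}[$k$-Clique]\label{hyp}
Detecting a $k$-clique in an $n$-node graph takes $n^{\omega k/3-o(1)}$ time.
\end{hypothesis}

Lincoln, Vassilevska Williams and Williams~\cite{LVW18} derived lower bounds for Shortest Cycle, Radius, Wiener Index and APSP in sparse graphs from this hypothesis and from its weighted and hypergraph relatives. Those assumptions have now been refuted. Alman and Vassilevska Williams~\cite{AV26} refuted the weighted ones. The Hyperclique Hypothesis was refuted in~\cite{Fis26,ALPPW26} and, for $3$-uniform hypergraphs, in~\cite{CIMY26}. Finally, Vassilevska Williams and Zamir~\cite{VZ26} count $k$-cliques in $n^{(\omega/3-c)k}$ time for large $k$, with an absolute constant $c>0$.

The reductions themselves remain valid. Let $\kappa$ be the infimum of all $x$ such that $k$-cliques can be detected in $O(n^{xk})$ time for all large $k$. For odd $k$, the reduction of~\cite{LVW18} turns a clique instance into a directed cycle instance with $m=O(n^{(k+1)/2})$ edges. So it gives the lower bound $m^{2\kappa-o(1)}$ for directed Shortest Cycle. The strength of this bound, and of many others, now depends on a quantitative question.

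\begin{center}
\emph{How far below the Ne\v{s}et\v{r}il--Poljak bound is $\kappa$?}
\end{center}

\paragraph{Our results.}
The best known bound on $\omega$ is $9/4$~\cite{Ope26}, so the classical algorithm gives $\kappa\le 0.75$. We show that $\kappa\le 0.7423$.

\begin{theorem}\label{thm:main}
For every fixed $k$, the $k$-cliques of an $n$-node graph can be counted deterministically in $O(n^{0.7423k+51})$ time. If $198$ divides $k$, the time is $O(n^{0.7423k})$.
\end{theorem}

Theorem~\ref{thm:main} comes from a reduction to rectangular matrix multiplication. Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. Let $H$ be the binary entropy function, and put
\[
\sigma=H(1/4)-H(1/8)=0.26771\ldots
\]

\begin{theorem}\label{thm:red}
Let $\alpha,\gamma,\mu,\nu$ be positive integers with $\mu\ge H(1/4)\,\nu$ and $\mu+\nu\le\alpha\le\gamma$. Let $k=2\alpha+\gamma+\mu+\nu$. For every $\eps>0$, the $k$-cliques of an $n$-node graph can be counted deterministically in time
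\[
O\bigl(n^{\,\omega(\alpha+\mu+\nu-\sigma\nu,\ \gamma,\ \alpha)+\eps}\bigr).
\]
\end{theorem}

In the classical reduction, the three arguments of $\omega(\cdot,\cdot,\cdot)$ add up to $k$. Here they add up to $k-\sigma\nu$. Table~\ref{tab} lists some resulting exponents.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$k$ & Exponent from \cite{NP85,EG04} & This paper & $(\alpha,\gamma,\mu,\nu)$\\
\hline
$11$ & $8.334$ & $\mathbf{8.209}$ & $(3,3,1,1)$\\
$12$ & $9$ & $\mathbf{8.966}$ & $(3,4,1,1)$\\
$15$ & $11.25$ & $\mathbf{11.177}$ & $(4,5,1,1)$\\
$198$ & $148.5$ & $\mathbf{146.974}$ & $(54,61,13,16)$\\
\hline
\end{tabular}
\caption{Exponents for counting $k$-cliques. Both columns use the matrix multiplication bound of Theorem~\ref{thm:rect}.}
\label{tab}
\end{table}

The algorithm evaluates arbitrary integer-weighted clique sums, so the usual applications follow.

\begin{corollary}\label{cor}
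The following can be done deterministically.
\begin{enumerate}
\item For any fixed $k$-vertex graph, count its induced or non-induced copies in an $n$-node graph in $O(n^{0.7423k+51})$ time.
\item Given a $2$-CSP on $N$ variables over a domain of size $q\ge2$, with nonnegative integer payoffs bounded by $N^{O(1)}$, count the assignments of each total payoff in $q^{0.7423N+O(1)}$ time.
\end{enumerate}
\end{corollary}

\paragraph{What we do not prove.}
This is a quantitative advance, and it does not determine $\kappa$. The first refutation of Hypothesis~\ref{hyp} is that of~\cite{VZ26}. We know their theorem through its statement in~\cite{JMN26}, which gives no value for $c$. At $\omega=9/4$ our bound is the smaller one provided $c<0.0077$. Their theorem also holds whatever $\omega$ turns out to be, whereas ours depends on the present rectangular bounds. In particular, our reduction cannot reach the exponent $2k/3$; see Section~\ref{sec:disc}.

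\paragraph{Overview.}
We split the clique into five blocks $A,B,C,U,V$. The classical approach would merge $U$ and $V$ with $A$ and multiply matrices of dimensions $|A||U||V|$, $|B|$ and $|C|$. It could equally well merge them with $B$. Each choice requires the full factor $|U||V|$. We write the answer as a sum of two terms, one for each choice, and in both terms this factor is polynomially smaller.

Two known tools are involved. Section~\ref{sec:rs} uses a Ruzsa--Szemer\'edi graph~\cite{RS78,Beh46} to express agreement on the choice in $V$ by three shorter equality tests. Section~\ref{sec:cliff} presents the identity behind Hrube\v{s}'s subquadratic sum-of-squares formulas~\cite{Hru24}. It performs two equality tests at a discount, at the price of producing two terms.

Sums over different partitions of the inputs also drive the hyperclique algorithm of Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26}, who point out that Hrube\v{s}'s result is a decomposition of this kind. Our contribution is in Section~\ref{sec:five}. There we find the two equality tests inside the clique sum, placed so that both terms can be evaluated by matrix multiplication. Section~\ref{sec:time} derives the running times, and Appendix~\ref{app} reviews earlier algorithms.

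\section{Preliminaries}

\paragraph{Definitions and notation.}
We write $[n]=\{1,\dots,n\}$. For a statement $P$, we write $[P]$ for its $0/1$ truth value. Logarithms are base $2$. We use the values
\[
H(1/4)=2-\tfrac34\log 3=0.81127\ldots,\qquad
H(1/8)=3-\tfrac78\log 7=0.54356\ldots
\]
We also use the standard estimates, valid when $\theta\le1/2$ and $\theta d$ is an integer,
\[
\frac{2^{H(\theta)d}}{d+1}\le\binom{d}{\theta d}\le\sum_{j\le\theta d}\binom dj\le 2^{H(\theta)d}.
\]
The model is the word RAM with $O(\log n)$-bit words, and $k$ is a constant. All weights are integers of $(\log n)^{O(1)}$ bits.

A \emph{$k$-clique sum} is specified by functions $f_{ij}:[n]^2\to\mathbb Z$ for $1\le i<j\le k$. Its value is
\[
\sum_{x_1,\dots,x_k\in[n]}\ \prod_{i<j}f_{ij}(x_i,x_j).
\]
If every $f_{ij}$ is the adjacency matrix of a simple graph, this is $k!$ times the number of $k$-cliques. We prove Theorems~\ref{thm:main} and~\ref{thm:red} for all clique sums.

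A \emph{five-block sum} is the same kind of expression with five variables $a,b,c,u,v$. They range over finite sets $A,B,C,U,V$, possibly of different sizes. We denote its ten weight functions by $f_{AB},f_{AC},\dots,f_{UV}$.

\paragraph{Matrix multiplication.}
We take $\omega(a,b,c)$ over $\mathbb Q$. It is symmetric, nondecreasing in each argument, homogeneous of degree one, and at least the sum of any two arguments. By clearing the denominators of a fixed bilinear algorithm, integer matrices of this shape with polylogarithmic-length entries can be multiplied in $O(n^{\omega(a,b,c)+\eps})$ time for every $\eps>0$. We use the following rectangular form of the bound $\omega\le9/4$.

\begin{theorem}[{\cite[Theorem 1.2]{ABZ26}}; see also \cite{Uzn26}]\label{thm:rect}
If $a\ge b\ge c>0$ and $c(a+b)\ge ab$, then
\[
\omega(a,b,c)\le\frac{(ab+bc+ca)^2}{4abc}.
\]
\end{theorem}

\paragraph{A simple reduction.}

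\begin{lemma}\label{lem:group}
Let $k=2\alpha+\gamma+\mu+\nu$. Let $A,B,C,U,V$ be explicitly listed sets of sizes at least $n^\alpha,n^\alpha,n^\gamma,n^\mu,n^\nu$, respectively. A $k$-clique sum can be converted into a five-block sum on these sets with the same value, in time nearly linear in the size of the ten new weight tables.
\end{lemma}
\begin{proof}
Partition the $k$ variables into groups of sizes $\alpha,\alpha,\gamma,\mu,\nu$. Identify the assignments of each group with distinct elements of the corresponding set. For each pair of groups, multiply the weights that run between them. Multiply the weights inside a group into one table that involves that group. Set every entry involving an unused element to zero.
\end{proof}

\section{Reduction from Three-Way Equality to Triangles}\label{sec:rs}

Three parties hold elements of a set $V$ and want to know whether all three are equal. The next lemma, which is the construction of Ruzsa and Szemer\'edi~\cite{RS78}, lets each pair compare labels from a set of size only $|V|^{1/2+o(1)}$.

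\begin{lemma}\label{lem:rs}
For every integer $D\ge3$, one can construct in $D^{2+o(1)}$ time a set $V$ and maps $p,q,r:V\to[D]$ with the following properties.
\begin{enumerate}
\item $D^2/2^{O(\sqrt{\log D})}\le|V|\le D^2$.
\item Any two of $p(v),q(v),r(v)$ determine $v$. Given two labels, one can find $v$, or report that none exists, in polylogarithmic time.
\item For all $v_A,v_B,v_C\in V$,
\[
[v_A=v_B=v_C]=[q(v_C)=q(v_A)]\,[r(v_A)=r(v_B)]\,[p(v_B)=p(v_C)].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M=\lfloor D/3\rfloor$. Behrend's construction~\cite{Beh46} gives, in $M^{1+o(1)}$ time, a set $\mathcal S\subseteq[M]$ of size $M/2^{O(\sqrt{\log M})}$ in which $s+s'=2s''$ forces $s=s'=s''$. Let $V=[M]\times\mathcal S$. For $v=(i,s)$ put
\[
p(v)=i,\qquad q(v)=i+s,\qquad r(v)=i+2s.
\]
The first property is immediate. For the second, solve two linear equations for $(i,s)$ and check that the solution lies in $V$.

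For the third, equal elements clearly pass all three tests. Conversely, write $v_X=(i_X,s_X)$ and suppose that the tests pass:
\[
i_C+s_C=i_A+s_A,\qquad i_A+2s_A=i_B+2s_B,\qquad i_B=i_C.
\]
Then $i_A-i_C$ equals both $s_C-s_A$ and $2s_B-2s_A$. Hence $s_A+s_C=2s_B$. So the three values $s_X$ coincide, and then so do the three values $i_X$.
\end{proof}

\section{Reduction from Equality to Anticommutation}\label{sec:cliff}

Fix positive integers $d$ and $h$, where $d$ is a multiple of $8$. Put
\[
D=2^{d/2},\qquad
U=\binom{[d]}{d/4}\times[h],\qquad
\mathcal E=\binom{[d]}{\le d/8}\times[h].
\]
Here $\binom{[d]}{d/4}$ and $\binom{[d]}{\le d/8}$ are the families of subsets of $[d]$ of size $d/4$ and of size at most $d/8$. For $u=(S,i)\in U$ and $e=(E,i')\in\mathcal E$, let
\[
\chi_e(u)=[E\subseteq S]\,[i=i'].
\]
The following identity is due to Hrube\v{s}~\cite{Hru24}. We state and prove it over the integers, in the form we need.

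\begin{lemma}\label{lem:cliff}
There are $D\times D$ signed permutation matrices $\Gamma_u$ $(u\in U)$, integers $t_e$ $(e\in\mathcal E)$, and an integer $\lambda>0$ such that, for all $u,u'\in U$,
\begin{equation}\label{eq:cliff}
\Bigl(\sum_{e\in\mathcal E}t_e\,\chi_e(u)\chi_e(u')\Bigr)
\bigl(\Gamma_u\Gamma_{u'}^{\T}+\Gamma_{u'}^{\T}\Gamma_u\bigr)
=2\lambda\,[u=u']\,I.
\end{equation}
The integers $t_e$ and $\lambda$ have $O(d\log d)$ bits and are computable in $d^{O(1)}$ time. The position and sign of the nonzero entry in any given row or column of $\Gamma_u$ are also computable in $d^{O(1)}$ time.
\end{lemma}
\begin{proof}
The matrices
\[
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad XZ
\]
anticommute in pairs. For $1\le j\le d/2$ define
\[
G_{2j-1}=Z^{\otimes(j-1)}\otimes X\otimes I_2^{\otimes(d/2-j)},\qquad
G_{2j}=Z^{\otimes(j-1)}\otimes XZ\otimes I_2^{\otimes(d/2-j)}.
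\]
These are $d$ signed permutation matrices of order $D$. Any two distinct ones anticommute in exactly one tensor factor and commute in the others, so they anticommute.

For $u=(S,i)$, let $\Gamma_u$ be the product of the $G_j$ with $j\in S$, in increasing order of $j$. It is a signed permutation matrix, so $\Gamma_u^{\T}=\Gamma_u^{-1}$. Its action on a basis vector, and that of its transpose, can be followed one factor at a time in $d^{O(1)}$ time.

Let $u'=(S',i')$. Moving $\Gamma_u$ past $\Gamma_{u'}$ gives one minus sign for each pair $(j,j')\in S\times S'$ with $j\ne j'$. There are $(d/4)^2-|S\cap S'|$ such pairs. This number has the parity of $d/4-|S\cap S'|=|S\setminus S'|$. Thus, when $|S\setminus S'|$ is odd, $\Gamma_u$ anticommutes with $\Gamma_{u'}$ and hence with its inverse $\Gamma_{u'}^{\T}$.

To deal with even values of $|S\setminus S'|$, let
\[
\pi(x)=\prod_{j=1}^{d/8}\Bigl(x-\frac d4+2j\Bigr),\qquad
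\lambda=\pi(d/4)=2^{d/8}(d/8)!\,.
\]
Newton's formula gives
\[
\pi(x)=\sum_{j=0}^{d/8}\tau_j\binom xj,\qquad
\tau_j=\sum_{l=0}^{j}(-1)^{j-l}\binom jl\pi(l).
\]
The $\tau_j$ are integers of $O(d\log d)$ bits. For $e=(E,i'')$ put $t_e=\tau_{|E|}$. Since $\binom{|S\cap S'|}{j}$ counts the $j$-element sets contained in both $S$ and $S'$, the scalar factor in~\eqref{eq:cliff} equals
\[
[i=i']\;\pi(|S\cap S'|).
\]

If $i\ne i'$, this factor is zero. If $|S\setminus S'|$ is even and positive, then $|S\cap S'|=d/4-2j$ for some $1\le j\le d/8$, and the factor is again zero. If $|S\setminus S'|$ is odd, the matrix factor is zero. The only remaining case is $u=u'$, where the two factors are $\lambda$ and $2I$.
\end{proof}

\section{Reduction from Five Blocks to Matrix Products}\label{sec:five}

Keep $d,h,D,U,\mathcal E$ from Section~\ref{sec:cliff}, and let $V$ be the set given by Lemma~\ref{lem:rs} for this $D$. Define
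\[
\Omega=\mathcal E\times[D]\times[D].
\]
The set $\Omega$ will replace $U\times V$. It is smaller because $D^2$ is about $|V|$, while $\mathcal E$ is exponentially smaller than $U$ as a function of $d$.

We use two copies $u,u'$ of the variable in $U$. Block $C$ will read $u$, and blocks $A$ and $B$ will both read $u'$. We use three copies $v_A,v_B,v_C$ of the variable in $V$, one for each of these blocks. For $\xi=(e,j,\ell)\in\Omega$, define
\begin{align*}
L_\xi(u,v_C,v_A)&=t_e\,\chi_e(u)\,[p(v_C)=\ell]\,[q(v_C)=q(v_A)]\;\Gamma_u\bigl(r(v_A),j\bigr),\\
R_\xi(u',v_B)&=\chi_e(u')\,[p(v_B)=\ell]\;\Gamma_{u'}^{\T}\bigl(j,r(v_B)\bigr),\\[4pt]
L'_\xi(u,v_C,v_B)&=t_e\,\chi_e(u)\,[q(v_C)=\ell]\,[p(v_B)=p(v_C)]\;\Gamma_u\bigl(j,r(v_B)\bigr),\\
R'_\xi(u',v_A)&=\chi_e(u')\,[q(v_A)=\ell]\;\Gamma_{u'}^{\T}\bigl(r(v_A),j\bigr),
\end{align*}
where $M(x,y)$ denotes the entry of a matrix $M$ in row $x$ and column $y$.

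\begin{lemma}\label{lem:id}
For all $u,u'\in U$ and $v_A,v_B,v_C\in V$,
\begin{multline}\label{eq:id}
2\lambda\,[u=u']\,[v_A=v_B=v_C]\\
=\sum_{\xi\in\Omega}L_\xi(u,v_C,v_A)\,R_\xi(u',v_B)
+\sum_{\xi\in\Omega}L'_\xi(u,v_C,v_B)\,R'_\xi(u',v_A).
\end{multline}
\end{lemma}
\begin{proof}
Put
\[
K=\sum_{e\in\mathcal E}t_e\chi_e(u)\chi_e(u'),\qquad
J=[q(v_C)=q(v_A)]\,[p(v_B)=p(v_C)].
\]
In the first sum on the right of~\eqref{eq:id}, summing over $e$ gives $K$. Summing over $\ell$ gives $[p(v_B)=p(v_C)]$. Summing over $j$ gives an entry of a matrix product. So the first sum equals
\[
JK\cdot\bigl(\Gamma_u\Gamma_{u'}^{\T}\bigr)\bigl(r(v_A),r(v_B)\bigr).
\]
In the second sum, summing over $\ell$ gives $[q(v_C)=q(v_A)]$, and the matrices appear in the opposite order. So the second sum equals
\[
JK\cdot\bigl(\Gamma_{u'}^{\T}\Gamma_u\bigr)\bigl(r(v_A),r(v_B)\bigr).
\]
By Lemma~\ref{lem:cliff}, the total is $2\lambda\,[u=u']\,[r(v_A)=r(v_B)]\,J$. The third property in Lemma~\ref{lem:rs} finishes the proof.
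\end{proof}

In the first term of~\eqref{eq:id}, the factor $L_\xi$ involves only variables read by $A$ and $C$, and $R_\xi$ only variables read by $A$ and $B$. The second term has the same form with $A$ and $B$ exchanged. This is what makes both terms triangle sums.

\begin{lemma}\label{lem:alg}
Consider a five-block sum on $A,B,C,U,V$, with $U$ and $V$ as above and $d=O(\log n)$. It can be evaluated with six integer matrix products. Three have dimensions
\[
\bigl(|A||\Omega|,\ |U||V|,\ |C|\bigr),\qquad
\bigl(|A||\Omega|,\ |U||V|,\ |B|\bigr),\qquad
\bigl(|A||\Omega|,\ |B|,\ |C|\bigr),
\]
and the other three have the same dimensions with $A$ and $B$ exchanged. The remaining work is polylogarithmic per entry of these matrices.
\end{lemma}
\begin{proof}
Put $g(c,u,v)=f_{CU}(c,u)f_{CV}(c,v)f_{UV}(u,v)$. The value of the five-block sum is
\[
F=\sum_{a,b,c}f_{AB}(a,b)\,f_{AC}(a,c)\,f_{BC}(b,c)\,\Phi(a,b,c),
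\]
where
\[
\Phi(a,b,c)=\sum_{u,v}g(c,u,v)\,f_{AU}(a,u)f_{BU}(b,u)\,f_{AV}(a,v)f_{BV}(b,v).
\]
Multiply~\eqref{eq:id} by
\[
g(c,u,v_C)\,f_{AU}(a,u')f_{BU}(b,u')\,f_{AV}(a,v_A)f_{BV}(b,v_B)
\]
and sum over $u,u',v_A,v_B,v_C$. This gives
\begin{equation}\label{eq:phi}
2\lambda\,\Phi(a,b,c)=\sum_{\xi\in\Omega}P(a,\xi;c)\,Q(a,\xi;b)+\sum_{\xi\in\Omega}P'(b,\xi;c)\,Q'(b,\xi;a),
\end{equation}
where
\begin{align*}
P(a,\xi;c)&=\sum_{u,v_C}\Bigl(\sum_{v_A}L_\xi(u,v_C,v_A)f_{AV}(a,v_A)\Bigr)\cdot g(c,u,v_C),\\
Q(a,\xi;b)&=\sum_{u',v_B}\Bigl(R_\xi(u',v_B)f_{AU}(a,u')\Bigr)\cdot\Bigl(f_{BU}(b,u')f_{BV}(b,v_B)\Bigr),\\
P'(b,\xi;c)&=\sum_{u,v_C}\Bigl(\sum_{v_B}L'_\xi(u,v_C,v_B)f_{BV}(b,v_B)\Bigr)\cdot g(c,u,v_C),\\
Q'(b,\xi;a)&=\sum_{u',v_A}\Bigl(R'_\xi(u',v_A)f_{BU}(b,u')\Bigr)\cdot\Bigl(f_{AU}(a,u')f_{AV}(a,v_A)\Bigr).
\end{align*}

Each of these four lines is a matrix product with inner index set $U\times V$. For $P$ and $Q$, the rows are indexed by $A\times\Omega$, and the columns by $C$ and $B$ respectively. For $P'$ and $Q'$, the roles of $A$ and $B$ are exchanged.

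Every entry of the factors can be computed in polylogarithmic time. This needs an argument only for the inner sums in $P$ and $P'$. In $P$, a nonzero summand must have $q(v_A)=q(v_C)$. Moreover, $r(v_A)$ must be the row of the unique nonzero entry in column $j$ of $\Gamma_u$. By Lemma~\ref{lem:rs}, at most one $v_A$ has these two labels, and we can find it. In $P'$, the labels $p(v_B)$ and $r(v_B)$ are forced in the same way.

Now substitute~\eqref{eq:phi} into the formula for $F$. The first term contributes
\[
F_1=\sum_{a,\xi,c}f_{AC}(a,c)\,P(a,\xi;c)\,
\Bigl(\sum_b\bigl(f_{AB}(a,b)\,Q(a,\xi;b)\bigr)\,f_{BC}(b,c)\Bigr).
\]
The expressions in the large parentheses are the entries of one matrix product of dimensions $(|A||\Omega|,|B|,|C|)$. One pass over these entries then gives $F_1$. The contribution $F_2$ of the second term is computed symmetrically. Finally, $F=(F_1+F_2)/(2\lambda)$. All integers involved have polylogarithmic length.
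\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $d$ be the least positive multiple of $8$ for which the set $V$ has at least $n^\nu$ elements. By Lemma~\ref{lem:rs},
\[
D^2=2^d=n^{\nu+o(1)},\qquad |V|=n^{\nu+o(1)}.
\]
Thus $\binom{d}{d/4}=n^{H(1/4)\nu+o(1)}$. Put $h=\bigl\lceil n^\mu/\binom{d}{d/4}\bigr\rceil$. Since $\mu\ge H(1/4)\nu$, we have
\[
h=n^{\mu-H(1/4)\nu+o(1)},\qquad n^\mu\le|U|\le n^{\mu+o(1)}.
\]
Consequently,
\[
|\Omega|\le h\cdot2^{H(1/8)d}\cdot D^2=n^{w+o(1)},\qquad\text{where } w=\mu+\nu-\sigma\nu.
\]

Apply Lemma~\ref{lem:group} with $|A|=|B|=n^\alpha$ and $|C|=n^\gamma$, and then apply Lemma~\ref{lem:alg}. Up to $o(1)$, the six products have exponents
\[
\omega(\alpha+w,\mu+\nu,\gamma),\qquad
\omega(\alpha+w,\mu+\nu,\alpha),\qquad
\omega(\alpha+w,\alpha,\gamma),
\]
each occurring twice. Since $\mu+\nu\le\alpha\le\gamma$, all three are at most $\omega(\alpha+w,\gamma,\alpha)$. Every table and matrix has at most $n^{\alpha+w+\gamma+o(1)}$ entries, so the remaining work fits within the same bound.
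\end{proof}

\section{Running Times for Cliques and Related Problems}\label{sec:time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $k=198j$ with $j\ge1$, and take
\[
(\alpha,\gamma,\mu,\nu)=j\cdot(54,61,13,16).
\]
The conditions of Theorem~\ref{thm:red} hold because $16H(1/4)<12.99$ and $29\le54\le61$. Since $16\sigma>4.28$, the first dimension has exponent at most $78.72j$. Theorem~\ref{thm:rect} applies to $(78.72,61,54)$, as $54\cdot139.72>78.72\cdot61$. It gives
\[
\omega(78.72,61,54)\le
\frac{(4801.92+3294+4250.88)^2}{4\cdot4801.92\cdot54}
=\frac{152443470.24}{1037214.72}<146.974.
\]
For small enough $\eps$, the running time is therefore $O(n^{146.974j})$. As $0.7423\cdot198=146.9754$, this is $O(n^{0.7423k})$.

Now let $k=198j+s$ with $0\le s<198$. Enumerate the values of $s$ variables. Each choice leaves a $198j$-clique sum, once the resulting unary weights are absorbed into pair tables. If $j=0$, the enumeration already solves the problem. The total exponent is at most
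\[
0.7423(k-s)+s=0.7423k+0.2577s<0.7423k+51.\qedhere
\]
\end{proof}

The first three rows of Table~\ref{tab} use $\mu=\nu=1$, so that $w=2-\sigma<1.733$. Theorem~\ref{thm:rect} gives
\begin{align*}
\omega(4.733,3,3)&\le 37.398^2/170.388<8.209,\\
\omega(4.733,4,3)&\le 45.131^2/227.184<8.966,\\
\omega(5.733,5,4)&\le 71.597^2/458.64<11.177.
\end{align*}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the first part, let $f_{ij}$ be the adjacency matrix of the host graph when $ij$ is an edge of the pattern. For a non-edge $ij$, let $f_{ij}(x,y)=[x\ne y]$ in the non-induced case. In the induced case, let it indicate that $x$ and $y$ are distinct and nonadjacent. The clique sum is the number of copies times the number of automorphisms of the pattern.

For the second part we follow Williams~\cite{Wil05}. Split the variables into $198$ groups of at most $\lceil N/198\rceil$ variables. Put $n=q^{\lceil N/198\rceil}$ and $\tau=2q^N$. Assign each constraint to one pair of groups that contains its variables. For assignments $x,y$ to groups $i,j$, let $f_{ij}(x,y)$ be $\tau$ raised to the total payoff of the constraints assigned to that pair. Give unused indices weight zero. These weights have $(\log n)^{O(1)}$ bits.

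The resulting $198$-clique sum is $\sum_t N_t\tau^t$, where $N_t$ is the number of assignments with payoff $t$. Since $N_t<\tau$, these numbers are the base-$\tau$ digits of the sum. The running time is $O(n^{146.974})\le q^{0.7423N+O(1)}$.
\end{proof}

\section{Discussion of the Clique Exponent}\label{sec:disc}

\paragraph{Both terms are needed.}
View $[u=u'][v_A=v_B=v_C]$ as a matrix with rows indexed by $(u,v_C,v_A)$ and columns indexed by $(u',v_B)$. It has rank $|U||V|$, and the same holds with $A$ and $B$ exchanged. So an identity using only one of the two forms in~\eqref{eq:id} would save nothing. Such rank bounds do not constrain a sum that mixes the two forms. The hyperclique algorithm of~\cite{ALPPW26} gets around the tensor rank bound of~\cite{LVW18} for the same reason.

\paragraph{The cost of imbalance.}
Blocks $A$ and $B$ must be interchangeable, and only one of them receives the index $\xi$ in each term. The products are therefore rectangular. With the bound of Theorem~\ref{thm:rect}, a small imbalance costs a quadratic amount, while the saving $\sigma\nu$ is linear. This is why there is a net gain.

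Better matrix multiplication cannot bring this reduction down to $2k/3$. The exponent in Theorem~\ref{thm:red} is at least $\alpha+w+\gamma$, and
\[
3(\alpha+w+\gamma)-2k=(\gamma-\alpha)+\mu+(1-3\sigma)\nu>0.
\]
Whether $\kappa<2/3$, and whether $\kappa>0$, are left open.

\paragraph{Sparse graph problems.}
With $\omega=9/4$, Hypothesis~\ref{hyp} would have given the lower bound $m^{3/2-o(1)}$ for directed Shortest Cycle through the reduction of~\cite{LVW18}. By Theorem~\ref{thm:main}, the bound $m^{2\kappa-o(1)}$ from that reduction is at most $m^{1.4846}$. The reduction runs from cliques to cycles, so our result gives no faster algorithm for the sparse problems themselves.

\appendix
\section{Prior Work on Clique Algorithms}\label{app}

\paragraph{Cliques.}
Itai and Rodeh~\cite{IR78} detected triangles with one matrix product. Ne\v{s}et\v{r}il and Poljak~\cite{NP85} extended this to larger cliques, and Eisenbrand and Grandoni~\cite{EG04} obtained the exponent $\omega(\lfloor k/3\rfloor,\lceil(k-1)/3\rceil,\lceil k/3\rceil)$. Vassilevska Williams and Zamir~\cite{VZ26} improved on $\omega k/3$ for large $k$. Jabal Ameli, Mohrin and Nederlof~\cite{JMN26} count $6$-cliques in $O(n^{5.97})$ time and logarithmic space. Our algorithm uses space polynomial in $n^k$.

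\paragraph{Constraint satisfaction.}
Williams~\cite{Wil05} reduced Max $2$-CSP to triangle counting, obtaining time $q^{\omega N/3}$ up to lower-order factors. His reduction with more parts carries any improvement for clique sums over to Max $2$-CSP, as in Corollary~\ref{cor}.

\paragraph{Sums of squares.}
Hrube\v{s}~\cite{Hru24} showed that a product of two sums of $n$ squares is a sum of $O(n^{1.62})$ squares of bilinear forms over $\mathbb C$. His construction combines products of anticommuting matrices with a low-degree polynomial in the intersection size of two sets. Lemma~\ref{lem:cliff} is that construction, with parameters chosen for the clique problem.

\begin{thebibliography}{ALPPW26}

\bibitem[ABZ26]{ABZ26} A.~Amanov, M.~van den Berg and J.~Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem[ALPPW26]{ALPPW26} J.~Alman, B.~Li, N.~Pant, K.~Pratt and R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

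\bibitem[AV26]{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem[Beh46]{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32:331--332, 1946.

\bibitem[CIMY26]{CIMY26} T.~M. Chan, R.~Itakura, Z.~Ma and Y.~Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813, 2026.

\bibitem[EG04]{EG04} F.~Eisenbrand and F.~Grandoni. On the complexity of fixed parameter clique and dominating set. \emph{Theoret. Comput. Sci.} 326:57--67, 2004.

\bibitem[Fis26]{Fis26} N.~Fischer. The hyperclique hypothesis is false. arXiv:2611.03880, 2026.

\bibitem[Hru24]{Hru24} P.~Hrube\v{s}. A subquadratic upper bound on sum-of-squares composition formulas. In \emph{CCC}, 2024.

\bibitem[IR78]{IR78} A.~Itai and M.~Rodeh. Finding a minimum circuit in a graph. \emph{SIAM J. Comput.} 7:413--423, 1978.

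\bibitem[JMN26]{JMN26} A.~Jabal Ameli, N.~Mohrin and J.~Nederlof. Counting 6-cliques in $O(n^{5.97})$ time and $O(\log n)$ space. arXiv:2611.24750, 2026.

\bibitem[LVW18]{LVW18} A.~Lincoln, V.~Vassilevska Williams and R.~Williams. Tight hardness for shortest cycles and paths in sparse graphs. In \emph{SODA}, 2018. arXiv:1712.08147.

\bibitem[NP85]{NP85} J.~Ne\v{s}et\v{r}il and S.~Poljak. On the complexity of the subgraph problem. \emph{Comment. Math. Univ. Carolin.} 26:415--419, 1985.

\bibitem[Ope26]{Ope26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.

\bibitem[RS78]{RS78} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. \emph{Colloq. Math. Soc. J\'anos Bolyai} 18:939--945, 1978.

\bibitem[Uzn26]{Uzn26} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\bibitem[VZ26]{VZ26} V.~Vassilevska Williams and O.~Zamir. Result on counting $k$-cliques, as stated in~\cite{JMN26} (reference 9 there).

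\bibitem[Wil05]{Wil05} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoret. Comput. Sci.} 348:357--365, 2005.

\end{thebibliography}
\end{document}
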